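# A computational trichotomy for the random subgraph model and other block models on arbitrary networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the random subgraph model, the latent clusters of a network determine the laws of its edge types but not the positions of its edges. We ask when the clusters can be fitted in polynomial time, whatever those positions are. Statistically, a diverging average degree is always enough. Computationally, there are three classes of block matrices, determined by which entries are equal. In the first class, a diverging degree is still enough. In the second, a polylogarithmic degree is enough under a convexity condition on the entries, and it is necessary under a standard assumption on noisy linear equations. In the third, the problem is NP-hard even at degree $N^{1-\varepsilon}$ on $N$ vertices. The main step is a version of the Bulatov–Zhuk theorem that tolerates false constraints. It rests on a new loop lemma for families of relations.

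## 1. Introduction

Stochastic block models have been a standard way to cluster networks since Holland, Laskey and Leinhardt (1983) and Nowicki and Snijders (2001). They are often fitted by maximizing a variational bound [Daudin, Picard and Robin (2008)], whose global maximizer is consistent [Celisse, Daudin and Pierre (2012)]. Polynomial-time methods with sharp guarantees are known for binary edges [Abbe and Sandon (2015)] and for typed edges [Yun and Proutière (2016)]. These guarantees require the edges to be placed at random according to a few blocks.

The random subgraph model (RSM) of Jernite et al. (2014) separates the positions of the edges from their types. Only the types depend on the clusters, so inference is conditional on the network. That network may be far from random: the one studied by Jernite et al. was assembled from attendance at church councils. Their algorithm is only guaranteed to reach a local optimum. It is therefore natural to ask whether any efficient algorithm succeeds on every network that carries enough information.

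Earlier work on fixed networks treats particular block matrices. Abbe et al. (2014) study two clusters under a spectral gap condition, and Abbe et al. (2018) study group synchronization on grids. Semi-random algorithms are known for unique games [Kolla, Makarychev and Makarychev (2011)], correlation clustering [Makarychev, Makarychev and Vijayaraghavan (2015)] and random planted constraints on an arbitrary hypergraph [Guruswami et al. (2023)]. Chen, Suh and Goldsmith (2016) determine statistical limits for pairwise differences on general graphs. They point to more general pairwise measurements, and ask whether computational gaps appear on general graphs.

In this paper we classify all block matrices according to whether such a gap exists for consistent estimation. Under a convexity condition, we also determine its size up to the exponent of a logarithm. The classification uses the algebraic theory of constraint satisfaction. Bulatov (2017) and Zhuk (2020) identified the constraint systems that can be solved exactly in polynomial time. If a small fraction of the constraints is false, only the smaller class of *bounded width* remains tractable [Dalmau and Krokhin (2013), Barto and Kozik (2016)]. We show that the whole Bulatov–Zhuk class is recovered, for binary constraints, once the number of false constraints at each variable is bounded. Such bounds can be estimated from the edge types.

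Several ingredients are borrowed.

- Denoising by Grothendieck's inequality follows Srebro and Shraibman (2005) and Guédon and Vershynin (2016).
- Guruswami et al. (2023) use graph decomposition to prepare noisy constraints for an exact solver.
- Prague consistency and absorption are due to Barto and Kozik (2012, 2014).
- The special role of rectangular relations is a theme of Zhuk (2020).
- The hardness gadget is the usual one of the algebraic approach [Barto et al. (2021); see also Jonsson, Krokhin and Kuivinen (2009)].

Section 2 gives the model, the results and the algorithm. Section 3 discusses examples, and Section 4 lists what remains open. The proofs are in the Appendix.

## 2. The model and its three classes

### 2.1. The probabilistic model

A network is a directed graph without self loops, with $N$ vertices and a set $E$ of $m$ edges. Its average degree is $d=m/N$. Each vertex $u$ has an unknown cluster $z_u\in[K]=\{1,\dots,K\}$, where $K\ge2$. The edges carry independent types $X_e\in[C]$, with
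$$P(X_{uv}=t)=\Pi_{z_uz_vt}.$$
The block matrix $\Pi$ is fixed and known, with positive rational entries. We assume that no two clusters have both the same row and the same column, since such clusters can be merged.

This is the RSM conditionally on its edges and clusters. Conversely, every pair $(E,z)$ arises from an RSM whose subgraphs are single vertices. A guarantee for all $(E,z)$ is thus the same as a guarantee for all subgraph partitions, edge probabilities and mixing proportions.

The distinct vectors $P_1,\dots,P_L$ among the $\Pi_{kk'}$ are called the *levels*. We write $\ell(k,k')=c$ when $\Pi_{kk'}=P_c$, and put
$$R_c=\{(k,k'):\ell(k,k')=c\}.$$

On an arbitrary network the clusters need not be identifiable. We therefore measure the error of a labeling $y\in[K]^N$ by the number of edges to which it gives the wrong law:
$$\Delta(y,z)=\#\{(u,v)\in E:\ \ell(y_u,y_v)\ne\ell(z_u,z_v)\}.$$
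This is, up to constant factors, the Kullback–Leibler divergence between the two models. An estimator $\hat z\in[K]^N$ is *consistent at degree* $d_N$, where $1\le d_N\le N-1$, if
$$\sup\ \mathbb E\,\Delta(\hat z,z)/m\to0\qquad(N\to\infty).$$
The supremum is over all networks of average degree at least $d_N$ and all $z$. Estimators may be randomized. Implicit constants depend only on $\Pi$, or on $w$ in Theorem 2.

### 2.2. Polymorphisms

An operation $f:[K]^r\to[K]$ *preserves* a relation if applying it coordinatewise to $r$ members of the relation gives a member. It is a *polymorphism* of $\Pi$ if it preserves every $R_c$. A *weak near-unanimity operation* (WNU) is an operation of arity at least two such that $f(x,\dots,x)=x$ and
$$f(y,x,\dots,x)=f(x,y,x,\dots,x)=\dots=f(x,\dots,x,y).$$

- $\Pi$ is in **class I** if it has WNU polymorphisms $f_3,f_4$ of arities three and four with $f_3(y,x,x)=f_4(y,x,x,x)$. This is the bounded width condition.
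- $\Pi$ is in **class II** if it has a WNU polymorphism but is not in class I.
- $\Pi$ is in **class III** if it has no WNU polymorphism.

The class depends only on which entries of $\Pi$ are equal. It can be decided by inspecting operations of arity at most four [Barto, Krokhin and Willard (2017)].

The levels are in *convex position* if none lies in the convex hull of the others. This holds when there are two levels, when the levels are affinely independent, or when they are permutations of one vector, as under symmetric noise. It also holds for every $\Pi$ when each edge is typed twice independently, because $\|P-P_c\|^2$ is a linear function of $P\otimes P$.

### 2.3. Main result

One lower bound uses the following assumption.

**Assumption L.** For every prime $q$ there is $\delta>0$ for which no randomized polynomial-time algorithm does the following. It receives $M$ arbitrary linear forms over $\mathbb Z_q$, each in three variables, and their values at an arbitrary unknown point. Each value has been replaced by a uniform one, independently with probability $\eta=1/\lceil M^\delta\rceil$. It returns a point at which an expected fraction $1-o(1)$ of the forms take their true values.

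This follows from the usual sparse LPN assumption with three variables per equation, which asserts hardness even for random forms [Alekhnovich (2003), Applebaum, Barak and Wigderson (2010), Dao et al. (2023)].

**Theorem 1.** *For every $\Pi$, a consistent estimator at degree $d_N$ exists if and only if $d_N\to\infty$. For polynomial-time estimators the following holds.*

1. *In class I, there is one that is consistent at every degree $d_N\to\infty$.*
2. *In class II, if the levels are in convex position, there is one with*
$$\mathbb E\,\Delta(\hat z,z)/m=O\big(\sqrt{(\log N)^5/d}\big)$$
*on every network with $d\ge1$. For every $\Pi$ in class II, under Assumption L, there is $c>0$ such that none is consistent at degree $c\sqrt{\log N}$.*
3. *In class III, for every $\varepsilon>0$, none is consistent at degree $N^{1-\varepsilon}$, unless $\mathrm{NP}=\mathrm{RP}$.*

Under the two complexity assumptions, a block matrix thus has no computational gap if and only if it is in class I.

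The theorem also classifies variational inference. Let $\Lambda(y)$ be the log-likelihood of the types under the labeling $y$. Fix $\Pi$ and mixing proportions bounded away from zero. The mean-field bound at a product law $\tau$ is then $\mathbb E_\tau\Lambda(Z)+O(N)$, up to a term independent of $\tau$. By Proposition A.6, when $d\to\infty$, maximizing this bound within $o(m)$ in expectation is equivalent to consistent estimation. In one direction one samples from $\tau$, and in the other one takes a point mass.

### 2.4. Inference with false constraints

The estimator first guesses the level of each edge. This gives a system of constraints, some of which are false. In class II even one false constraint can defeat an exact solver. The next result handles this.

**Theorem 2.** *Fix a WNU $w$ on $[K]$. An instance consists of variables, constraints $e=(u,v,R_e)$ with $u\ne v$ and $R_e\subseteq[K]^2$ preserved by $w$, and integers $b_u\ge1$ with sum $\beta$. Suppose that some assignment $z$ violates at most $b_u$ constraints at each variable $u$. Then Algorithm 1 finds an assignment violating $O(\beta\log^2(2\beta))$ constraints, in time polynomial in $\beta$ and the size of the instance.*

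For a set $I$ and a relation $\rho$, write $I+\rho=\{y:(x,y)\in\rho\text{ for some }x\in I\}$. A bar denotes closure under $w$.

The algorithm maintains a set $H_{uv}$ of candidate values for $(z_u,z_v)$, with $H_{vu}=H_{uv}^{-1}$. Initially $H_{uv}=[K]^2$ for $u\neq v$, and $H_{uu}$ is the diagonal. We identify $H_{uu}$ with a set $D_u\subseteq[K]$, and put
$$R'_e=R_e\cap H_{uv},\qquad A=\{s:\ (s_u,s_v)\in\bar H_{uv}\text{ for all }u,v\}.$$

The *implication graph* has $b_u$ copies of a node $(u,I)$ for each $u$ and each $I\subseteq D_u$. Let $n\le2^K\beta$ be its number of nodes, and let $\alpha=O(\log n)$ be the approximation factor in (Q4) below. There are two kinds of arcs.

- A *hard* arc, of capacity $2^{K+1}\alpha n$, joins every copy of $(u,I)$ to every copy of $(v,J)$ whenever $I+H_{uv}\subseteq J$.
- For each constraint $e$ and each $I\subseteq D_u$, a *soft* arc of capacity one joins the first copy of $(u,I)$ to the first copy of $(v,I+R'_e)$. The same is done with $e$ reversed.

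The *ratio* of a cut $(W,U\setminus W)$ is the capacity of the arcs from $W$ to $U\setminus W$, divided by $|W||U\setminus W|$.

> **Algorithm 1.** Repeat Steps 1–4 until the sets $H_{uv}$ no longer change.
>
> 1. Delete from $H_{uv}$ each pair that is not $(s_u,s_v)$ for any $s\in A$.
> 2. Delete from $H_{uv}$ the pairs outside $D_u\times D_v$. Delete $a$ from $D_u$ if it has no partner in some $H_{uv}$.
> 3. Delete $a$ from $D_u$ if it has no partner in $R'_e$ for more than $b_u$ constraints $e$ at $u$.
> 4. If Steps 1–3 changed nothing, clear all marks and split the implication graph recursively, starting from the set $U$ of all nodes. Find a cut of $U$ by (Q4). If its ratio is at most $2^{K+1}\alpha/|U|$, mark the constraints giving arcs from $W$ to $U\setminus W$, and recurse on both sides. Otherwise, or if $|U|=1$, call $U$ *final*. Whenever $(u,I)$ and $(v,J)$ lie in the same final set, delete from $H_{uv}$ the pairs $(a,a')$ for which exactly one of $a\in I$ and $a'\in J$ holds.
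>
> Discard the marked constraints, and those whose $R'_e$ does not project onto both $D_u$ and $D_v$. Solve the remaining constraints exactly.

False constraints may survive, so it is not obvious that the last system has a solution. This will follow from a statement about algebras.

An *algebra* is here a finite set with a WNU $w$, and a *subuniverse* is a nonempty subset closed under $w$. A relation is *subdirect* if it projects onto both factors. Let $\mathcal R$ be a family of subdirect subuniverses of $A^2$. A *word* $p=\rho_1\cdots\rho_n$ is a nonempty sequence of members of $\mathcal R$ or their inverses. It also denotes their composition, read from left to right. Let $\theta(p)$ be the equivalence relation generated by the letters of $p$. We call $\mathcal R$ a *Prague family* if for every word $p$ there is $k$ with $p^k=\theta(p)$. The same equality then holds for all larger $k$.

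**Theorem 3.** *Every Prague family on an algebra $A$ has a common loop: there is $s\in A$ with $(s,s)\in\rho$ for all $\rho\in\mathcal R$.*

The existence of a loop in each relation separately follows from the loop lemma of Barto, Kozik and Niven (2009). Prague systems with many variables are solvable under bounded width [Barto and Kozik (2014)], but not under a WNU alone. Theorem 3 shows that a WNU suffices when there is one variable. We apply it by treating the whole solution set $A$ as the domain of a single variable.

## 3. Examples and comparisons

**Class I.** The operation returning $y$ if $y=z$, and $x$ otherwise, is a majority operation in $(x,y,z)$. It preserves singletons, graphs of permutations, and all binary relations on two elements. A majority polymorphism gives class I, with $f_4$ ignoring its last argument. Class I therefore contains all models with $K=2$, all matrices with distinct entries, and group synchronization, in which the level is $k^{-1}k'$.

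**Class II.** Take the four clusters $k=(k_1,k_2)\in\mathbb Z_2^2$ and three levels in convex position, with
$$R_1=\{k'_2=k_1\},\qquad R_{2+c}=\{k'_2=k_1+1,\ k'_1=k_1+k_2+c\},\quad c=0,1.$$
These affine sets are preserved by the WNU $x+y+z$. Equality of first coordinates is expressed by having a common $R_1$-successor. The equation $a_1+a'_1+a''_1=c$ is expressed by the existence of $k,k'$ with $k_1=a_1$, $R_1(a',k)$, $R_{2+c}(k,k')$ and $k'_1=a''_1$. Linear equations can thus be encoded, which excludes bounded width.

**Class III.** The simulations of Jernite et al. (2014) use one level on the diagonal of $\Pi$ and another elsewhere, with $K=3$. The relations are equality and inequality, and inequality on three or more elements has no WNU polymorphism. This simple design is therefore in class I for $K=2$ and in class III for $K\ge3$. Its good behavior in simulations depends on the networks and clusters used there.

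## 4. Conclusion and further work

The pattern of equal entries in the block matrix decides whether the RSM can be fitted efficiently at the statistical threshold on every network. Under convex position, it also decides whether the required degree is polylogarithmic or nearly linear.

Three limitations remain. In class II, the exponents $1/2$ and $5$ do not match, and we do not determine the required degree when convex position fails. We treat $\Pi$ as known. Finally, the lower bounds concern the worst network and clustering. They do not apply to a fixed number of subgraphs with fixed mixing proportions.

## Appendix: Proofs

### A.1. Quoted results

A subuniverse $B$ *absorbs* an algebra $A$ if some composition $t$ of $w$ takes a value in $B$ whenever all its arguments but at most one are in $B$. If $B$ absorbs $A$ and meets a subuniverse $A'$, then $B\cap A'$ absorbs $A'$. We call $A$ *absorption-free* if only $A$ absorbs it. A subdirect relation is *linked* if it is connected as a bipartite graph.

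**(Q1)** Systems of constraints from a fixed finite set of relations preserved by a WNU can be decided and solved in polynomial time [Bulatov (2017), Zhuk (2020)]. Singletons are preserved, so values may be prescribed.

**(Q2)** In class I, a randomized polynomial-time algorithm takes a system of constraints $R_c$ of which a fraction $1-\varepsilon$ can be satisfied, and violates an expected fraction $O(\log\log(1/\varepsilon)/\log(1/\varepsilon))$ [Barto and Kozik (2016)].

**(Q3)** Let $\rho$ be a subdirect subuniverse of $A\times A'$. If $B$ absorbs $A$, then $B+\rho$ absorbs $A'$. If $\rho$ is linked and both algebras are absorption-free, then $\rho=A\times A'$ [Barto and Kozik (2012), the Absorption Theorem]. The first statement covers images and preimages under surjective homomorphisms.

**(Q4)** In a directed graph with at most $n$ nodes, a cut whose ratio is within a factor $\alpha=O(\log n)$ of the minimum can be found in polynomial time [Leighton and Rao (1999)].

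**(Q5)** For a polymorphism $f:[K]^\Sigma\to[K]$ and a map $\pi:\Sigma\to\Sigma'$, put $f^\pi(\varphi)=f(\varphi\circ\pi)$.

- In class III, one can assign a point $\xi(f)\in\Sigma$ to each polymorphism so that $\xi(f^\pi)=\pi(\xi(f))$.
- In class II, there is a prime $q$ for which one can assign weights $\xi(f)\in\mathbb Z_q^\Sigma$, summing to one, so that $\xi(f^\pi)$ is the image of $\xi(f)$ under $\pi$.

See Maróti and McKenzie (2008), Barto and Kozik (2014), Barto, Krokhin and Willard (2017), and Barto, Opršal and Pinsker (2018).

Results (Q2) and (Q5) apply because every unary polymorphism $\sigma$ is a permutation. Indeed $\ell(\sigma k,\sigma k')=\ell(k,k')$, so two clusters with the same image would have the same row and column.

### A.2. Common loops

Let $Q$ be an absorption-free algebra with at least two elements and no nontrivial congruence. Call a subuniverse of a finite power of $Q$ *tame* if its projection on each coordinate is $Q$ or a single point. Projections of tame relations are tame.

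**Proposition A.1.** *Let $R\subseteq Q^I\times Q^J$ be tame. If $x$ and $y$ are on opposite sides of one connected component of the bipartite graph $R$, then $(x,y)\in R$.*

*Proof.* In a subdirect subuniverse of $Q^2$, connectedness defines a congruence on each side. The relation is therefore either linked, and then full by (Q3), or the graph of a bijection. It follows that fixing one coordinate of a tame relation, at a value that it takes, gives a tame relation.

A tame relation $T$ is absorption-free, by induction on $|T|$. Let $T'$ absorb $T$, with $|T|>1$, and choose a coordinate on which $T$ projects onto $Q$. The projection of $T'$ absorbs $Q$, so it equals $Q$. Thus $T'$ meets every fiber of $T$ over this coordinate, and absorbs it. The fibers are smaller and tame, so $T'=T$.

Now consider all walks $(x_0,y_1,x_1,\dots,y_h,x_h)$ in the graph $R$. They form a tame relation, since each $x_i$ and each $y_i$ ranges over a whole projection of $R$. Fix $x_0=x$, one coordinate at a time. For large $h$, the projections on $x_h$ and $y_h$ are the two sides of the component of $x$. Both sides are tame, hence absorption-free. By (Q3), the component is complete. ∎

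**Proposition A.2.** *Let $\mathcal R$ be a Prague family on $A$, with $|A|>1$. There is a proper subuniverse $B$ such that the relations $\rho\cap B^2$ form a Prague family on $B$.*

*Proof.* A *walk with pattern* $\rho_1\cdots\rho_n$ is a sequence $s_0,\dots,s_n$ with $(s_{i-1},s_i)\in\rho_i$. Applying a composition of $w$ to walks with a common pattern gives a walk with that pattern.

*Case 1: $A$ has a proper absorbing subuniverse.* Form a directed graph on the proper absorbing subuniverses. It has an arc from $I$ to $I+\rho$ for each letter $\rho$ with $I+\rho\ne A$, which is legitimate by (Q3). Choose $B$ in a strong component with no outgoing arc.

If $B+\rho\ne A$, then $B+p=B$ for some word $p$ beginning with $\rho$. Hence $B=B+p^k=B+\theta(p)$, and so $B+\rho=B$. In all cases $B\subseteq B+\rho$. This holds for inverse letters too, so each $\rho\cap B^2$ is subdirect in $B^2$.

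Let $p^k=\theta(p)$, let $a,b\in B$ be $\theta(p)$-equivalent, and let $t$, of arity $r$, witness the absorption. Regard $p^{kr}$ as $r$ blocks $p^k$. Choose two walks inside $B$ with this pattern, one starting at $a$ and one ending at $b$.

For $i=1,\dots,r$, form a walk that follows the first one before block $i$ and the second one after block $i$. Within block $i$, use any connecting walk in $A$. It exists because its endpoints are $\theta(p)$-equivalent. At each position, at most one of these $r$ walks is outside $B$. Applying $t$ gives a walk inside $B$ from $a$ to $b$ with pattern $p^{kr}$. This proves the Prague property on $B$.

*Case 2: $A$ is absorption-free.* Let $\mu$ be a maximal proper congruence, let $Q=A/\mu$, and let $B$ be any $\mu$-class. Then $Q$ is absorption-free and has no nontrivial congruence, and $B$ is a subuniverse.

For a letter $\rho$ and large $h$, the Prague property gives
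$$\theta(\rho)=(\rho^{-1}\rho)^h=(\rho\rho^{-1})^h\rho.\tag{1}$$
In particular $\theta(\rho)$ is a congruence. We claim that
$$\text{if }\rho\not\subseteq\mu,\text{ then every element has a $\rho$-successor in every $\mu$-class.}\tag{2}$$
Consider the relation $\{(s,s'/\mu):(s,s')\in\rho\}\subseteq A\times Q$. Connectedness in it defines a congruence of $Q$. If this congruence were equality, then $\rho^{-1}\rho\subseteq\mu$, and (1) would give $\rho\subseteq\mu$. The relation is therefore linked, and (Q3) proves (2). The claim applies to $\rho^{-1}$ too. Hence every $\rho\cap B^2$ is subdirect, whether or not $\rho\subseteq\mu$.

Let $p=\rho_1\cdots\rho_n$ with $p^k=\theta(p)$, and put $\tilde p=\theta(\rho_1)\cdots\theta(\rho_n)$. Let $a,b\in B$ be connected inside $B$ by the letters of $p$ and their inverses. There is a walk inside $B$ from $a$ to $b$ with pattern
$$p^k\,\tilde p^{\,|B|}\,p^k.$$
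To obtain it, take any walk inside $B$ with pattern $p^k$ starting at $a$, and any such walk ending at $b$. Their other endpoints are connected inside $B$. One pass of $\tilde p$ can make any single connecting step, or stay still.

We now replace the middle letters $\theta(\rho_j)$ by $\rho_j$, one at a time, and show that a walk inside $B$ always remains. Let $\sigma_1\cdots\sigma_h$ be the current pattern, and let $\sigma_i=\theta(\rho)$ be the letter to replace.

Let $W^-$ be the set of all walks in $A$ that start at $a$ and have pattern $\sigma_1\cdots\sigma_{i-1}$. Let $W^+$ be the set of all walks in $A$ that end at $b$ and have pattern $\sigma_{i+1}\cdots\sigma_h$. Both are subuniverses of powers of $A$. The first pattern begins with $p^k$ and the second ends with $p^k$. Hence the last entries of the walks in $W^-$ fill the whole $\theta(p)$-class $\Omega$ of $a$, and so do the first entries of the walks in $W^+$.

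Take all pairs in $W^-\times W^+$ whose adjacent ends are related by $\rho$, and reduce every entry modulo $\mu$. This gives a relation $R\subseteq Q^i\times Q^{h-i+1}$.

Every walk in $W^-$ or $W^+$ occurs in some pair, since $\rho$ is subdirect on $\Omega$. The projection of $R$ on a position $j<i$ is therefore the set of classes meeting $\{a\}+\sigma_1\cdots\sigma_j$. It is $\{B\}$ if these letters are all contained in $\mu$. Otherwise it is $Q$, by (2) and because letters contained in $\mu$ preserve the set of classes reached. Positions $j\ge i$ are symmetric. So $R$ is tame.

Cut the current walk inside $B$ at the letter $\sigma_i$. By (1), the two ends are joined by a zigzag of $\rho$-steps within $\Omega$. Its vertices are alternately last entries of walks in $W^-$ and first entries of walks in $W^+$. The two constant tuples $(B,\dots,B)$ are therefore connected in $R$. By Proposition A.1, they form a pair of $R$. This is a walk inside $B$ with $\sigma_i$ replaced by $\rho$.

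After all replacements we have a walk inside $B$ from $a$ to $b$ with pattern $p^{2k+|B|}$. This proves the Prague property on $B$. ∎

Applying Proposition A.2 repeatedly leaves one element, on which every relation is subdirect. This proves Theorem 3.

### A.3. Analysis of Algorithm 1

**Proposition A.3.** *The algorithm never deletes $(z_u,z_v)$ from $H_{uv}$. It discards $O(\beta\log^2(2\beta))$ constraints and runs in polynomial time.*

*Proof.* As long as no true pair has been deleted, $z\in A$, so Steps 1 and 2 delete none. The value $z_u$ has a partner in $R'_e$ for every constraint that $z$ satisfies, so Step 3 deletes none either.

In Step 4, an accepted cut has capacity at most
$$2^{K+1}\alpha\min(|W|,|U\setminus W|).\tag{3}$$
This is less than the capacity of a hard arc. The cut thus has no hard arc from $W$ to $U\setminus W$, and it does not separate copies of a node.

Call $(u,I)$ *true* if $z_u\in I$. Suppose that a set $U$ in the recursion has $n_1>0$ true nodes and $n_0>0$ false nodes, counting copies. Every arc from a true node to a false node is soft and comes from a constraint violated by $z$. A constraint gives at most one arc out of a given node, and at most $2^K$ arcs into it. Since $(u,I)$ has $b_u$ copies, there are at most $\min(n_1,2^Kn_0)$ such arcs within $U$.

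The cut from true to false nodes therefore has ratio at most $2^{K+1}/|U|$. By (Q4), the set $U$ is split. So all nodes of a final set have the same truth value, and Step 4 deletes no true pair.

A node lies on the smaller side of at most $\log_2n$ cuts. Summing (3) shows that at most $2^{K+1}\alpha n\log_2n$ constraints are marked. Since Step 3 is stable at the end, at most $K\beta$ other constraints are discarded.

Every round but the last deletes a pair, so there are polynomially many rounds. Step 1 and the final solution use (Q1), for the finite set of unary and binary relations preserved by $w$. ∎

**Proposition A.4.** *The constraints that are kept have a common solution.*

*Proof.* We use the final sets $H_{uv}$. Each is subdirect in $D_u\times D_v$, by Step 2. The set $A$ is an algebra. By Step 1, its projection on $(u,v)$ contains $H_{uv}$, and hence equals $\bar H_{uv}$. For each kept constraint, put
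$$\rho_e=\{(s,s')\in A^2:\ (s_u,s'_v)\in\bar R'_e\}.$$
This is a subdirect subuniverse of $A^2$, and its inverse has the same form with $e$ reversed. Since $\bar R'_e\subseteq R_e$, a common loop is a solution. By Theorem 3, it suffices to show that the $\rho_e$ form a Prague family.

Let $p=\rho_1\cdots\rho_h$, where $\rho_i$ comes from the oriented constraint $(u_i,v_i,R'_i)$. Extend the indices periodically. Write
$$x_0,x_1,x_2,\ldots=u_1,v_1,u_2,v_2,\ldots,\qquad T_0,T_1,T_2,\ldots=R'_1,H_{v_1u_2},R'_2,\ldots$$
Each $T_j$ is subdirect in $D_{x_j}\times D_{x_{j+1}}$ and contained in $H_{x_jx_{j+1}}$.

Fix $i$ and $a\in D_{x_i}$, and put $I_j=\{a\}+T_i\cdots T_{j-1}$. The sequence $(j\bmod 2h,I_j)$ is periodic from some index $j_0>i$ on. The nodes $(x_j,I_j)$ with $j\ge j_0$ therefore lie on a closed walk of hard arcs and arcs of unmarked constraints.

This walk lies in one final set. Otherwise, the first cut separating it would contain one of its arcs from $W$ to $U\setminus W$, which is impossible. Since Step 4 is stable, for $j,j'\ge j_0$ we have
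$$c\in I_j\iff c'\in I_{j'}\qquad\text{for all }(c,c')\in H_{x_jx_{j'}}.\tag{4}$$
In particular, $I_j=I_{j'}$ when $x_j=x_{j'}$.

Choose $j_1\ge j_0$ congruent to $i$ modulo $2h$. Take a walk from $a$ with pattern $T_i\cdots T_{j_1-1}$. It ends in $I_{j_1}$. Apply (4) to each of its steps, with indices shifted by $j_1-i$. This shows that $a\in I_{j_1}$ if and only if the endpoint is in $I_{2j_1-i}=I_{j_1}$. Hence $a\in I_{j_1}$. By (4) again, $\{a\}+H_{x_ix_j}\subseteq I_j$ for all $j\ge j_0$.

There are finitely many choices of $a$ and of $i$ modulo $2h$. So $H_{x_ix_j}\subseteq T_i\cdots T_{j-1}$ whenever $j-i$ is large. A composition of subuniverses is a subuniverse, and therefore
$$\bar H_{x_ix_j}\subseteq\bar T_i\cdots\bar T_{j-1}.$$
Every pair in $\bar H_{v_iu_{i+1}}$ is realized by an element of $A$. We conclude that *every sufficiently long factor of the periodic word $ppp\cdots$ is reflexive on $A$*.

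Now let $(s,s')\in\rho_i$. Padding with reflexive factors on both sides gives $(s,s')\in p^k$ for all large $k$. For the reverse pair, use $\bar R'_i\subseteq\bar H_{u_iv_i}$ to choose $s''\in A$ with $s''_{u_i}=s_{u_i}$ and $s''_{v_i}=s'_{v_i}$. Split $p^k$ into three long factors, the first ending with $\rho_i$ and the third beginning with $\rho_i$.

- The first contains $(s',s')$, hence $(s',s'')$, because only coordinate $v_i$ of the endpoint matters.
- The second contains $(s'',s'')$.
- The third contains $(s,s)$, hence $(s'',s)$, because only coordinate $u_i$ of the starting point matters.

Thus $(s',s)\in p^k$. For large $k$, the relation $p^k$ contains the identity, all letters of $p$ and their inverses. It is contained in $\theta(p)$, so one of its powers equals $\theta(p)$. ∎

Propositions A.3 and A.4 prove Theorem 2.

### A.4. Estimation

For an $N\times N$ matrix $F$, let $\gamma(F)$ be the infimum of $\max_u\|a_u\|\max_v\|a'_v\|$ over all representations $F_{uv}=\langle a_u,a'_v\rangle$. This is a norm. Taking tensor products shows that it is submultiplicative for entrywise products. If $|F|\le1$ and $F$ is constant on an $r\times r$ block partition, then $\gamma(F)\le\sqrt r$.

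**Proposition A.5.** *Let $(W_e)_{e\in E}$ be independent and centered, with $|W_e|\le1$. With probability at least $1-e^{-N}$, every $F$ satisfies*
$$\Big|\sum_{e\in E}W_eF_e\Big|\le5\gamma(F)\sqrt{Nm}.$$

*Proof.* For fixed signs $a_u,a'_v$, Hoeffding's inequality gives $\sum W_{uv}a_ua'_v\le\sqrt{6Nm}$, except with probability $e^{-3N}$. There are $4^N$ choices of signs. Grothendieck's inequality passes from signs to vectors of norm at most one, at the cost of a factor less than two. ∎

Let $Y_e\in\{0,1\}^C$ be the indicator vector of $X_e$, and let $G_{uv}=\Pi_{z_uz_v}$, so that $\mathbb EY_e=G_e$.

**Proposition A.6.** *There are $c_1,c_2>0$ such that, with probability $1-O(e^{-N})$, every labeling $y$ satisfies*
$$c_1\Delta(y,z)-O(\sqrt{Nm})\le\Lambda(z)-\Lambda(y)\le c_2\Delta(y,z)+O(\sqrt{Nm}).$$
*A consistent estimator at degree $d_N$ exists if and only if $d_N\to\infty$.*

*Proof.* The mean of $\Lambda(z)-\Lambda(y)$ is a sum of $\Delta(y,z)$ Kullback–Leibler divergences between distinct levels. For the fluctuations, apply Proposition A.5 to each coordinate $t$ of $Y-G$, with $F_{uv}=\log\Pi_{y_uy_vt}$. In particular, the maximum likelihood estimator has $\mathbb E\Delta/m=O(d^{-1/2})$.

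Conversely, suppose that $d_N\le d_0$ along a subsequence, with $d_0$ an integer. Use as many disjoint complete directed graphs on $2d_0+2$ vertices as possible. Fix two labelings of such a graph that give different levels to some edge, and choose between them independently in each copy. Since $\Pi$ is positive, every estimator errs on that edge with probability bounded below in each copy. Thus $\mathbb E\Delta/m$ does not tend to zero. ∎

**Proposition A.7.** *The upper bounds in parts 1 and 2 of Theorem 1 hold.*

*Proof.* Assume $m\ge N$. Draw independent fair signs $s_e$, and let $E_1$ and $E_2$ be the edges with signs $+1$ and $-1$.

*Guessing the levels.* Minimize $\sum_{e\in E_1}\|Y_e-\hat G_e\|^2$ within additive error one, subject to $\gamma(\hat G^{(t)})\le K$ for each coordinate $t$. This is a semidefinite program, and $G$ is feasible. Comparison with $G$ and Proposition A.5 give
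$$\sum_{e\in E_1}\|\hat G_e-G_e\|^2\le2\sum_{e\in E_1}\langle Y_e-G_e,\hat G_e-G_e\rangle+1=O(\sqrt{Nm}).$$
The matrix $\|\hat G_{uv}-G_{uv}\|^2$ has bounded $\gamma$-norm. By Proposition A.5 with $W_e=s_e$, its sums over $E_1$ and $E_2$ differ by $O(\sqrt{Nm})$.

Let $\hat c_e$ be the index of the level nearest to $\hat G_e$. With probability $1-O(e^{-N})$, these guesses are wrong on only $O(\sqrt{Nm})$ edges of $E$.

*Class I.* Apply (Q2) to the constraints $R_{\hat c_e}$, $e\in E$. The labeling $z$ violates a fraction $O(d^{-1/2})$ of them. The output therefore has $\mathbb E\Delta/m=O(\log\log d/\log d)$ as $d\to\infty$.

*Class II.* By convex position, there are $\kappa>0$ and functions $g_c:[C]\to[-1,1]$ with mean zero under $P_c$ and mean at least $\kappa$ under every other level. Put
$$V_u=\sum_{e\in E_2,\ e\ni u}g_{\hat c_e}(X_e),\qquad r_u=\sqrt{6\deg(u)\log N},\qquad b_u=\max\{1,\lceil(V_u+r_u)/\kappa\rceil\}.$$

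Condition on the signs and on the types in $E_1$. The guesses are then fixed, and the types in $E_2$ are independent. If $f_u$ edges of $E_2$ at $u$ are guessed wrongly, then $\kappa f_u\le\mathbb EV_u\le f_u$. By Hoeffding's inequality, $|V_u-\mathbb EV_u|\le r_u$ for all $u$, except with probability $2N^{-2}$. On this event $f_u\le b_u$ for all $u$. By the Cauchy–Schwarz inequality,
$$\beta=\sum_ub_u=O\Big(N+\sum_uf_u+\sum_ur_u\Big)=O(\sqrt{Nm\log N}).$$

Run Algorithm 1 on the constraints $R_{\hat c_e}$, $e\in E_2$, with these bounds. Return an arbitrary labeling if it fails. By Theorem 2, the output $\hat z$ gives the wrong level to $O(\sqrt{Nm}\,(\log N)^{5/2})$ edges of $E_2$.

For every labeling $y$, the indicator matrix of $\ell(y_u,y_v)\ne\ell(z_u,z_v)$ has $\gamma$-norm at most $K$. By Proposition A.5 with $W_e=s_e$, the same bound therefore holds on $E_1$. The exceptional events add $O(N^{-2})$ to $\mathbb E\Delta/m$. ∎

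### A.5. Lower bounds

Both reductions start from $M$ *tests* on variables with values in a finite set $F$. Test $j$ involves three distinct variables $i_1,i_2,i_3$ and has a set $\Sigma_j\subseteq F^3$, with coordinate maps $\pi_1,\pi_2,\pi_3$. An unknown assignment $x$ satisfies $x_{(j)}:=(x_{i_1},x_{i_2},x_{i_3})\in\Sigma_j$ for every $j$.

- In class III, the tests are the clauses of a satisfiable 3-SAT formula. Here $F=\{0,1\}$, and $\Sigma_j$ is the set of seven satisfying triples.
- In class II, $F=\mathbb Z_q$ with $q$ from (Q5), and $\Sigma_j=F^3$. Test $j$ has a linear form $\lambda_j$ with true value $a_j=\lambda_j(x_{(j)})$.

In both cases $\Sigma_j$ projects onto $F^2$ on each pair of coordinates.

*Sites and links.* For each test $j$ and each map $\psi:\Sigma_j\to[K]$, define a *site* $[j,\psi]$ as follows.

- If $\psi$ is the constant $k$, it is a site $k$ shared by all tests.
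- If $\psi=\varphi\circ\pi_r$ with $\varphi$ nonconstant, it is a site $(i_r,\varphi)$ shared by all tests containing $i_r$.
- Otherwise it belongs to test $j$ alone.

The projection property makes these cases unambiguous. Distinct maps of one test give distinct sites. The *true label* of $[j,\psi]$ is $\psi(x_{(j)})$, which agrees on shared sites.

A *fixed link* of test $j$ is an ordered pair $(\psi,\psi')$, possibly with $\psi=\psi'$, such that $\ell(\psi(s),\psi'(s))$ does not depend on $s\in\Sigma_j$. Its true level is known without $x$. In class II we add as *probe links* all pairs $(\varphi\circ\lambda_j,k)$ and $(k,\varphi\circ\lambda_j)$ that are not already fixed links, for $\varphi:F\to[K]$ and $k\in[K]$. Their true levels depend only on $a_j$. Each test has at least one link and at most a constant number $J$.

*The network.* Let $D\ge K$ be an integer. Replace each site $y$ by a cloud of $2Dn_y$ vertices, where $n_y$ is the number of tests containing $y$. All vertices of the cloud have the true label of $y$. This defines $z$.

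If $t$ tests have a link from $y$ to $y'$, draw $tD^2$ edges from the cloud of $y$ to the cloud of $y'$, uniformly without replacement and without self loops. This is possible because $t\le n_y$. Distribute them at random, giving $D^2$ to each of the $t$ links. Then $N\asymp MD$, $m\asymp MD^2$ and $d\asymp D$.

**Proposition A.8.** *With probability at least $1-e^{-N}$ over the network, the following holds. From any labeling $\hat z$ one can compute in polynomial time an assignment $\hat x$ that satisfies all but a fraction*
$$O\big(\Delta(\hat z,z)/m+D^{-1/2}\big)$$
*of the clauses, in class III, or of the equations $\lambda_j(\hat x_{(j)})=a_j$, in class II.*

*Proof.* Let $g(y)$ be a most frequent label of $\hat z$ in the cloud of $y$. Call a link *broken* if $g$ gives it the wrong level, and let $h$ be the number of broken links.

For a broken link from $y$ to $y'$, every edge between vertices labeled $g(y)$ and $g(y')$ has the wrong level. Such pairs form a fraction at least $1/(2K^2)$ of the available pairs, also when $y=y'$. Hoeffding's inequality holds for sampling without replacement [Hoeffding (1963)]. Together with a union bound over the $K^N$ labelings, it shows that, with probability at least $1-e^{-N}$, every $\hat z$ satisfies
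$$\Delta(\hat z,z)\ge\frac{hD^2}{2K^2}-\sqrt{Nm\log(eK)}.$$
Hence $h/M=O(\Delta/m+D^{-1/2})$. It remains to define $\hat x$ so that it satisfies every test with no broken link.

For such a test, $f_j(\psi)=g([j,\psi])$ is a polymorphism, by the definition of the fixed links. The function $f_j^{\pi_r}$ is read from the sites of variable $i_r$ and the constant sites. It is therefore a function $f'_{i_r}$ that does not depend on $j$. Below, $\hat x_i$ is chosen arbitrarily when $f'_i$ is not a polymorphism. Only finitely many values of $\xi$ are needed, so they can be stored in a table.

In class III, put $\hat x_i=\xi(f'_i)$. By (Q5), $\hat x_{(j)}=\xi(f_j)\in\Sigma_j$.

In class II, write $\mathrm{bar}(f)=\sum_s\xi(f)_s\,s$, and put $\hat x_i=\mathrm{bar}(f'_i)$. By (Q5), $\mathrm{bar}(f^\pi)=\pi(\mathrm{bar}(f))$ for linear $\pi$. Thus $\hat x_{(j)}=\mathrm{bar}(f_j)$.

Let $\sigma(k)=g(k)$ be the restriction of $f_j$ to constants. It is a unary polymorphism, hence a permutation preserving levels. The links between $\varphi\circ\lambda_j$ and the constants show that $f_j(\varphi\circ\lambda_j)$ has the same row and column as $\sigma(\varphi(a_j))$. These two clusters are therefore equal. So $f_j^{\lambda_j}$ is obtained from the unary polymorphism $\sigma$ by sending its one coordinate to $a_j$, and $\xi(f_j^{\lambda_j})$ is the unit weight at $a_j$. This gives
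$$\lambda_j(\hat x_{(j)})=\mathrm{bar}(f_j^{\lambda_j})=a_j.\qquad∎$$

**Proposition A.9.** *The lower bounds in parts 2 and 3 of Theorem 1 hold.*

*Proof. Class III.* All links are fixed, so the types can be sampled from their true law without knowing $x$. Take $D=M^a$, with the integer $a$ so large that $a/(a+1)>1-\varepsilon$. Then $d\ge N^{1-\varepsilon}$ for large $M$.

By Proposition A.8, a consistent polynomial-time estimator would satisfy an expected fraction $1-o(1)$ of the clauses of every satisfiable formula. By the PCP theorem [Arora et al. (1998)], it is NP-hard to distinguish satisfiable formulas from those in which every assignment violates a fixed fraction of the clauses. Hence $\mathrm{NP}=\mathrm{RP}$.

*Class II.* We are given only the noisy values $\tilde a_j$ of Assumption L. The network does not depend on them, and the types on fixed links are sampled as before.

Let $\pi_0$ be the smallest entry of $\Pi$. Choose $D$ as the largest integer with $\pi_0^{JD^2}\ge\eta$. Then $D\asymp\sqrt{\log M}$, so $d\ge c\sqrt{\log N}$ for some $c>0$.

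Let $\nu_a$ be the joint law of the types on the probe edges of test $j$ when $a_j=a$. Let $\bar\nu$ be the average of these $q$ laws. There are at most $JD^2$ such edges, so every outcome has $\nu_a$-probability at least $\eta$. Therefore
$$\nu'_a=\frac{\nu_a-\eta\bar\nu}{1-\eta}$$
is a probability law, on at most $1/\eta$ outcomes. Its average over $a$ is $\bar\nu$.

Sample the probe types of test $j$ from $\nu'_{\tilde a_j}$. After averaging over the noise in $\tilde a_j$, their law is
$$(1-\eta)\nu'_{a_j}+\eta\bar\nu=\nu_{a_j},$$
independently for different tests. Given the network, the types thus follow the model with labeling $z$ exactly. By Proposition A.8, a polynomial-time estimator consistent at degree $c\sqrt{\log N}$ would contradict Assumption L. ∎

Propositions A.6, A.7 and A.9 prove Theorem 1.
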